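\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\BM}{\mathcal{BM}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\supp}{supp}
\newtheorem{Theorem}{Theorem}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}

\title{On the two-dimensional Euler equations with measure vorticity of infinite energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Delort's theorem gives global weak solutions of the two-dimensional incompressible Euler equations when the initial vorticity is a nonnegative bounded measure in $H^{-1}$. Without the last condition, which excludes point vortices in particular, Poupaud obtained solutions only up to a defect measure carried by the atoms of the vorticity. We prove that this defect is zero. It follows that the symmetrized vorticity equation has a global solution for every bounded measure whose singular part is nonnegative. In the plane, the vanishing viscosity and point vortex approximations converge to such solutions along subsequences, with no assumption on the energy. We also treat point vortices in a merely integrable background, and mirror-symmetric measures.
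\end{abstract}

\section{Introduction}

\subsection{Motion of a two-dimensional ideal fluid}

We consider an ideal incompressible fluid in a domain $\Omega$, which is either $\R^2$ or a bounded simply connected open set with smooth boundary. Its vorticity $\om$ and its velocity $u$ satisfy
\begin{gather}
\partial_t\om+\div(\om u)=0,\qquad \om|_{t=0}=\om_0, \label{euler}\\
u(t,x)=\int_\Omega\big(K(x-y)+R(x,y)\big)\,\om(t,y)\,dy,\qquad K(x):=\frac{x^\perp}{2\pi|x|^2}, \label{BS}
\end{gather}
where $x^\perp:=(-x_2,x_1)$. In the plane, $R=0$. In a bounded domain, $R(x,\cdot)$ is the harmonic function such that
\begin{equation}\label{Rbdry}
K(x-y)+R(x,y)=0\quad\text{for }x\in\Omega,\ y\in\partial\Omega,
\end{equation}
and $R$ is continuous on $\Omega\times\overline\Omega$.

\subsection{Measures as initial vorticity}

Delort \cite{Delort} proved the global existence of weak solutions when $\om_0$ is a nonnegative bounded measure in $H^{-1}_{loc}$, that is, with locally finite kinetic energy. An integrable part of any sign may be added \cite{VW}. In Schochet's presentation \cite{Schochet95}, the nonlinearity is a quadratic form in $\om$ whose kernel is bounded, and discontinuous only on the diagonal. One can therefore pass to the limit if the vorticity does not concentrate at points, and such concentrations are ruled out by the sign and the energy together.

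The same mechanism gives the convergence of the vanishing viscosity approximation \cite{Majda} and of vortex methods \cite{LX,Schochet96}. It was extended to mirror-symmetric vorticities by Lopes Filho, Nussenzveig Lopes and Xin \cite{LNX01,LNX06}, and to mirror-symmetric flows around a moving body by Sueur \cite{Sueur}. The recent preprint \cite{Li} addresses the vortex sheet problem without a sign condition.

These works concern flows of locally finite energy. Yet the symmetrized equation makes sense for every bounded measure, and it contains the point vortex system \cite{Schochet96}. Moreover, the planar Navier--Stokes equations are well posed for every bounded measure \cite{GMO,GG}. It is thus natural to ask whether the energy assumption can be dropped from Delort's theorem.

This is known for special data. Existence holds for $\om_0\in L^1$ \cite{BBC}. It also holds for the vortex-wave system, in which point vortices move in a background vorticity, when the background is in $L^\infty$ \cite{MP91} or in $L^p$ with $p>2$ \cite{LMN}. The inviscid limit has been justified for finitely many point vortices \cite{Gallay} and for regular vortex-wave data \cite{NN}. For a general nonnegative measure, the best result we know of is that of Poupaud \cite{Poupaud}, recalled in Section \ref{secdefect}, in which the equation contains an additional unknown.

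\subsection{Weak formulation}

We denote by $\BM(\Omega)$ the space of bounded signed Radon measures on $\Omega$, with the weak-$*$ topology of the dual of $C_0(\Omega)$. For $\om\in\BM(\Omega)$ we write $\om=\om_+-\om_-$ for the Jordan decomposition, $|\om|:=\om_++\om_-$, $\|\om\|:=|\om|(\Omega)$ and $\la\om,g\ra:=\int g\,d\om$. Measures and test functions are extended by zero outside $\Omega$.

For $\phi\in C_c^\infty(\Omega)$ we set
\begin{align*}
H_\phi(x,y)&:=\tfrac12\big(\nabla\phi(x)-\nabla\phi(y)\big)\cdot K(x-y)\quad\text{if }x\neq y,\qquad H_\phi(x,x):=0,\\
R_\phi(x,y)&:=\tfrac12\big(\nabla\phi(x)\cdot R(x,y)+\nabla\phi(y)\cdot R(y,x)\big).
\end{align*}
Both functions are bounded, and $|H_\phi|\leq\|\nabla^2\phi\|_\infty$. We may therefore define
\[
\Q_\phi[\om]:=\iint(H_\phi+R_\phi)(x,y)\,d\om(x)\,d\om(y).
\]

\begin{Definition}[Weak solution]\label{defweak}
A weakly-$*$ continuous map $\om:[0,\infty)\to\BM(\Omega)$ is a weak solution of \eqref{euler}--\eqref{BS} if $\om(0)=\om_0$ and if, for all $\phi\in C_c^\infty(\Omega)$ and $t\geq0$,
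\begin{equation}\label{weak}
\la\om(t),\phi\ra-\la\om_0,\phi\ra=\int_0^t\Q_\phi[\om(s)]\,ds.
\end{equation}
\end{Definition}

This is the formulation of \cite{Schochet95,Schochet96}. For smooth solutions it follows from \eqref{euler}--\eqref{BS} by symmetrizing in $x$ and $y$. For flows of locally finite energy it is the usual weak vorticity formulation. The convention $H_\phi(x,x)=0$ expresses that a point vortex in the plane does not move itself. The velocity formulation is not available for our data, since $u$ need not be in $L^2_{loc}$.

\subsection{The defect measure}\label{secdefect}

The form $\Q_\phi$ is not weakly-$*$ continuous, even on nonnegative measures. For example, two unit vortices in the plane at the points $\pm z(t)$, with $|z(t)|=\eps$, converge to $2\delta_0$ as $\eps\to0$. Along this family $\Q_\phi$ oscillates in time with an amplitude which in general does not tend to zero, whereas $\Q_\phi[2\delta_0]=0$.

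Poupaud \cite{Poupaud} described the possible loss. In our notation, he proved that every nonnegative $\om_0\in\BM(\R^2)$ gives rise to a global solution of
\begin{equation}\label{defect}
\la\om(t),\phi\ra-\la\om(0),\phi\ra=\int_0^t\Big(\Q_\phi[\om(s)]+\la D(s),\nabla^2\phi\ra\Big)\,ds .
\end{equation}
Here $D(t)$ is a measure with values in the \emph{trace-free} symmetric matrices, weakly-$*$ measurable in $t$, such that
\begin{equation}\label{atomic}
|D(t)|\leq C\sum_{z}\om(t,\{z\})^2\,\delta_z\quad\text{for almost every }t.
\end{equation}
A defect of the same kind appears in the gyrokinetic limit with a point charge \cite{Miot}. To our knowledge, it has remained open whether $D$ can be nonzero, and whether \eqref{weak} can be solved for all nonnegative measures. The second question is nontrivial even when $\om_0$ has no atom, because without an energy bound nothing is known to prevent atoms from forming later.

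\subsection{Approximate solutions}

The following notion covers all the approximations that we use.

\begin{Definition}\label{defapprox}
A sequence of weakly-$*$ continuous maps $\om^n:[0,\infty)\to\BM(\Omega)$ is a sequence of approximate solutions if $M:=\sup_{n,t}\|\om^n(t)\|$ is finite and if, for all $\phi\in C_c^\infty(\Omega)$ and $t\geq0$,
\begin{equation}\label{approx}
\la\om^n(t)-\om^n(0),\phi\ra=\int_0^t\!\iint\big(k_n(|x-y|)H_\phi+R_\phi\big)\,d\om^n\,d\om^n\,ds+\nu_n\int_0^t\la\om^n,\Delta\phi\ra\,ds .
\end{equation}
Here $\nu_n\to0$, and the $k_n:[0,\infty)\to[0,1]$ are Borel functions which tend to $1$ uniformly on $[\delta,\infty)$ for every $\delta>0$.

We say that the sequence does not concentrate dipoles if, for all $T>0$ and all compact $\mathcal K\subset\Omega$,
\begin{equation}\label{nodipole}
\lim_{\delta\to0}\ \limsup_{n\to\infty}\int_0^T\!\iint_{\mathcal K\times\mathcal K}\mathbf 1_{\{|x-y|\leq\delta\}}\,d\om^n_+(t,x)\,d\om^n_-(t,y)\,dt=0 .
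\end{equation}
\end{Definition}

Condition \eqref{nodipole} is automatic for nonnegative vorticities. Unlike the criterion of \cite{Delort,Schochet95}, it allows vorticity of either sign to concentrate, provided that the two signs do not concentrate together.

\subsection{Main results}

Our main result removes the energy assumption from Delort's theorem.

\begin{Theorem}\label{thmexist}
Let $\om_0\in\BM(\Omega)$ have a nonnegative singular part with respect to the Lebesgue measure. Then \eqref{euler}--\eqref{BS} has a global weak solution, which is a limit of smooth solutions. For every $t\geq0$, the singular part of $\om(t)$ is nonnegative and $\|\om(t)\|\leq\|\om_0\|$. If $\om_0\geq0$, then $\om(t)\geq0$.
\end{Theorem}

The heart of the matter is the next statement, which involves neither a sign nor an approximation.

\begin{Theorem}\label{thmdefect}
Let $\om:[0,T]\to\BM(\Omega)$ be weakly-$*$ continuous, and let $D$ be a weakly-$*$ measurable family of measures with trace-free symmetric values. Assume that \eqref{defect} holds for all $\phi\in C_c^\infty(\Omega)$ and $t\in[0,T]$, and that for some constant $\Lambda$,
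\begin{equation}\label{dominated}
|D(t)|\leq\Lambda|\om(t)|\quad\text{for almost every }t.
\end{equation}
Then, for almost every $t$, the measure $D(t)$ has no atom. In particular, \eqref{defect} and \eqref{atomic} imply that $D=0$.
\end{Theorem}

Thus all of Poupaud's solutions are weak solutions. We deduce the following convergence criterion.

\begin{Theorem}\label{thmconv}
Let $(\om^n)_n$ be a sequence of approximate solutions which does not concentrate dipoles, with $\om^n(0)\to\om_0$ weakly-$*$. Then a subsequence converges weakly-$*$, locally uniformly in time, to a weak solution with initial vorticity $\om_0$.
\end{Theorem}

In particular, the set of nonnegative weak solutions of mass at most $M$ is compact. In the plane we draw four further consequences. We write $\tilde x:=(x_1,-x_2)$.

\begin{Theorem}\label{thmappli}
Let $\Omega=\R^2$.
\begin{enumerate}[(i)]
\item Let $\om_0$ be as in Theorem \ref{thmexist}, and let $\nu_n\to0^+$. The Navier--Stokes solutions with viscosity $\nu_n$ and initial vorticity $\om_0$ have a subsequence which converges to a weak solution of \eqref{euler}--\eqref{BS}.
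\item Let $\om^n$ be solutions of the point vortex system with positive intensities and bounded total intensity, such that $\om^n(0)\to\om_0$ weakly-$*$. Then a subsequence converges to a weak solution of \eqref{euler}--\eqref{BS}.
\item Let $\om_0=\sum_{j=1}^N\gamma_j\delta_{a_j}+f_0$, with $\gamma_j>0$ and $f_0\in L^1\cap L^p$, $1\leq p\leq\infty$. There is a global weak solution of the form
\[
\om(t)=\sum_{j=1}^N\gamma_j\delta_{z_j(t)}+f(t),
\]
where $z_j\in C^{1/2}_{loc}([0,\infty))$, $z_j(0)=a_j$, and $\|f(t)\|_{L^q}\leq\|f_0\|_{L^q}$ for $q=1,p$.
\item Let $\om_0\in\BM(\R^2)$ be odd under $x\mapsto\tilde x$ and nonnegative in $\{x_2>0\}$. There is a global weak solution with the same two properties.
\end{enumerate}
\end{Theorem}

Part (iii) solves the vortex-wave system in the range $1\leq p\leq2$ not covered by \cite{LMN}. In that range the background velocity need not be defined at the points $z_j$, so the system is understood in the sense of Definition \ref{defweak}; the trajectories are allowed to meet. Part (iv) is the theorem of \cite{LNX01} without the energy assumption.

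We make no claim about uniqueness, nor about sequences which concentrate dipoles. As in Delort's theorem, the test functions vanish near $\partial\Omega$, and we do not exclude that vorticity is absorbed by the boundary; see \cite{ILNS}.

Our test functions resemble a device of Sueur \cite{Sueur}. To deal with an immersed body, he splits a test field into two parts. One is a \emph{slowly varying lift}, which agrees with the rigid velocity on the body and is cut off so far away that its contribution to the nonlinearity is small. The other is accessible to Delort's argument. We regard an atom of the vorticity as a rigid body of zero size, and we test the equation with similar lifts of rigid motions. They do not see the defect. The lift of a rotation then shows that, at almost every time, an atom neither spreads nor moves at the parabolic scale, and this leaves no room for a defect.

The use of the moment of inertia to localize a vortex goes back to Marchioro and Pulvirenti \cite{MP93}. Parabolic rescalings combined with second moments are also familiar from the study of collapses in the Keller--Segel system \cite{Suzuki}.

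\section{Proof}

We first show that a limit of approximate solutions satisfies \eqref{defect} with a purely atomic defect. Sections \ref{seclift}--\ref{secvanish} then prove Theorem \ref{thmdefect}, from which Theorem \ref{thmconv} follows. The last three sections check \eqref{nodipole} in each of the applications.

\subsection{Temporal estimate}

We will use the following standard compactness property twice. Its proof is recalled in the appendix.

\begin{Lemma}\label{ascoli}
Let $\mathcal O\subset\R^2$ be open and let $\mu^n:[0,T]\to\BM(\mathcal O)$ be uniformly bounded. Assume that, for each $\phi\in C_c^\infty(\mathcal O)$, the functions $t\mapsto\la\mu^n(t),\phi\ra$ are uniformly Lipschitz for $n$ large. Then there is a weakly-$*$ continuous $\mu$ such that, along a subsequence, $\la\mu^n(t),g\ra\to\la\mu(t),g\ra$ uniformly in $t$ for all $g\in C_0(\mathcal O)$. Moreover $\mu^n(t)\otimes\mu^n(t)\to\mu(t)\otimes\mu(t)$ weakly-$*$ for every $t$.
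\end{Lemma}

Let $(\om^n)_n$ be as in Theorem \ref{thmconv}. The integrands in \eqref{approx} are bounded uniformly in $n$ and $s$. By Lemma \ref{ascoli} and a diagonal argument, we may assume that $\om^n$ converges in the above sense, on every interval $[0,T]$, to some $\om$ with $\om(0)=\om_0$ and $\|\om(t)\|\leq M$.

\subsection{A decomposition of the nonlinearity}

The next proposition is Poupaud's construction \cite{Poupaud}, adapted to signed measures.

\begin{Proposition}\label{propdefect}
For every $T>0$, the limit $\om$ satisfies \eqref{defect} on $[0,T]$, with a trace-free symmetric $D$ which satisfies \eqref{atomic} with $C=1$.
\end{Proposition}

\begin{proof}
For $z\neq0$ let
\[
S(z):=\frac{z\otimes z^\perp+z^\perp\otimes z}{8\pi|z|^2},
\]
and let $S(0):=0$. This matrix is symmetric and trace-free, and $|S|\leq1$. By Taylor's formula,
\[
|H_\phi(x,y)-\nabla^2\phi(x):S(x-y)|\leq C_\phi|x-y| .
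\]
Let $\beta:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Set $\beta_\delta(x,y):=\beta(|x-y|/\delta)$. We split the kernel in \eqref{approx} as
\begin{equation}\label{split}
k_nH_\phi+R_\phi=\big[(1-\beta_\delta)H_\phi+R_\phi\big]+\beta_\delta k_n\,\nabla^2\phi(x):S(x-y)+e_{n,\delta},
\end{equation}
where
\[
|e_{n,\delta}|\leq C_\phi\Big(\delta+\sup_{r\geq\delta/2}|1-k_n(r)|\Big).
\]

For small $\delta$, the bracket in \eqref{split} belongs to $C_0(\Omega\times\Omega)$. In the plane this is because $K$ decays at infinity, and in a bounded domain it follows from \eqref{Rbdry}. Its integral against $\om^n(t)\otimes\om^n(t)$ therefore converges to its integral against $\om(t)\otimes\om(t)$. As $\delta\to0$ the latter tends to $\Q_\phi[\om(t)]$, by dominated convergence and since $H_\phi(x,x)=0$.

For the second term, we define measures $D^{n,\delta}(t)$ with trace-free symmetric values by
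\[
\la D^{n,\delta}(t),G\ra:=\iint\beta_\delta k_n\,G(x):S(x-y)\,d\om^n(t,x)\,d\om^n(t,y),
\]
for matrix-valued $G\in C_0(\Omega)$. They are bounded by $M^2$ in the dual of $L^1(0,T;C_0(\Omega))$. We take weak-$*$ limits along subsequences, first as $n\to\infty$ for each $\delta=1/j$, and then as $j\to\infty$. Call the result $D$. Passing to the same limits in \eqref{approx} gives \eqref{defect}.

It remains to bound $D$. Let $G\in C_c(\Omega)$, and let $\eta\geq0$ be continuous on $[0,T]$. Then
\[
\Big|\int_0^T\eta\,\la D^{n,\delta},G\ra\,dt\Big|\leq\int_0^T\eta\iint\beta_\delta\,|G(x)|\,d|\om^n|\,d|\om^n|\,dt .
\]
We now use the identity
\[
|\om^n|\otimes|\om^n|=\om^n\otimes\om^n+2\,\om^n_+\otimes\om^n_-+2\,\om^n_-\otimes\om^n_+ .
\]
By \eqref{nodipole}, the last two terms do not contribute in the double limit. In the first one we let $n\to\infty$ by Lemma \ref{ascoli}, and then $\delta\to0$ by dominated convergence. This yields
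\[
\Big|\int_0^T\eta\,\la D,G\ra\,dt\Big|\leq\int_0^T\eta(t)\sum_z|G(z)|\,\om(t,\{z\})^2\,dt .
\]
Letting $\eta$ vary, and letting $G$ run through a countable dense set, we obtain \eqref{atomic}.
\end{proof}

\subsection{A slowly varying lift}\label{seclift}

From here to the end of Section \ref{secvanish}, $(\om,D)$ is as in Theorem \ref{thmdefect}. The number $M:=\sup_{[0,T]}\|\om(t)\|$ is finite by weak-$*$ continuity. We set $D(t)=0$ on a null set of times, so that \eqref{dominated} holds for all $t$. We write
\[
F(t,\phi):=\Q_\phi[\om(t)]+\la D(t),\nabla^2\phi\ra ,
\]
which is linear in $\phi$.

\begin{Lemma}\label{goodtimes}
Almost every $t_0\in(0,T)$ has the following property. For all $\phi\in C_c^\infty(\Omega)$ and all $g\in C_0(\R^2)$, as $\tau\to0^+$,
\begin{equation}\label{lebesgue}
\frac1\tau\int_{t_0}^{t_0+\tau}F(t,\phi)\,dt\to F(t_0,\phi),\qquad
\frac1\tau\int_{t_0}^{t_0+\tau}\la\om_\pm(t),g\ra\,dt\to\la\om_\pm(t_0),g\ra .
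\end{equation}
\end{Lemma}

The proof is in the appendix. We fix such a time $t_0$ and an arbitrary point $z\in\Omega$. Our goal is to show that $D(t_0,\{z\})=0$. After a translation in space and time, we may assume that $t_0=0$ and $z=0$. We put
\[
m:=\om(0,\{0\}).
\]

Let $B_r$ be the closed disk of radius $r$ centered at $0$, and fix $r_0\leq1$ such that $B_{4r_0}\subset\Omega$. Constants denoted by $C$ may depend on $M$, $\Lambda$, $r_0$ and $\Omega$. We also fix $\chi\in C_c^\infty(\R^2;[0,1])$, equal to $1$ on $B_1$ and supported in $B_2$.

If $\phi$ is supported in $B_{2r}$ with $r\leq r_0$, then
\begin{equation}\label{crude}
\|\nabla\phi\|_\infty+\|R_\phi\|_\infty\leq Cr\|\nabla^2\phi\|_\infty,\qquad |F(t,\phi)|\leq C\|\nabla^2\phi\|_\infty .
\end{equation}
The last bound improves when $\nabla^\perp\phi$ is a rigid velocity near the origin. We say that $\phi$ is \emph{rigid on $B_\rho$} if it agrees there with a function of the form $a+b\cdot x+c|x|^2$. For $0<\rho\leq r$ we introduce the weight
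\[
\Theta_{\rho,r}(x):=\min\Big\{\frac{|x|}{\rho},\,1,\,\frac r{|x|}\Big\}.
\]
It belongs to $C_0(\R^2)$ and vanishes at the origin.

\begin{Lemma}\label{lift}
Let $0<\rho\leq r\leq r_0$. If $\phi\in C_c^\infty(\Omega)$ is supported in $B_{2r}$ and rigid on $B_\rho$, then for all $t$,
\[
|F(t,\phi)|\leq C\|\nabla^2\phi\|_\infty\Big(\la|\om(t)|,\Theta_{\rho,r}\ra+r\Big).
\]
\end{Lemma}

\begin{proof}
We may assume that $\|\nabla^2\phi\|_\infty=1$, and we write $\Theta$ for $\Theta_{\rho,r}$. We claim that
\begin{equation}\label{Hlocal}
|H_\phi(x,y)|\leq C\big(\Theta(x)+\Theta(y)\big).
\end{equation}
By symmetry, suppose that $|x|\leq|y|$. There are three cases.
\begin{itemize}
\item If $|y|\leq\rho$, then $\nabla\phi(x)-\nabla\phi(y)=2c(x-y)$ is orthogonal to $K(x-y)$, so $H_\phi(x,y)=0$.
\item If $\rho<|y|\leq4r$, then $\Theta(y)\geq1/4$, while $|H_\phi|\leq1$.
\item If $|y|>4r$, then $H_\phi(x,y)=0$ unless $|x|\leq2r$. In that case $|x-y|\geq|y|/2$, and \eqref{crude} gives $|H_\phi(x,y)|\leq Cr/|y|=C\Theta(y)$.
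\end{itemize}
This proves \eqref{Hlocal}. Together with \eqref{crude}, it gives the required bound for $\Q_\phi[\om(t)]$.

On $B_\rho$ the Hessian of $\phi$ is a multiple of the identity, so its product with the trace-free measure $D(t)$ vanishes there. Since $\Theta\geq1/2$ on $B_{2r}\setminus B_\rho$, we deduce from \eqref{dominated} that
\[
|\la D(t),\nabla^2\phi\ra|\leq\Lambda\,|\om(t)|(B_{2r}\setminus B_\rho)\leq2\Lambda\la|\om(t)|,\Theta\ra .\qedhere
\]
\end{proof}

\subsection{Non-dispersion of the atoms}

We now observe the solution at the spatial scale $\rho$ during the time $\rho^2$. For small $\rho>0$ and $s\in[0,1]$, define $\om^\rho(s)\in\BM(\R^2)$ by
\[
\la\om^\rho(s),g\ra:=\la\om(\rho^2s),g(\cdot/\rho)\ra .
\]
Then $\|\om^\rho(s)\|\leq M$, and $\om^\rho(0)\to m\delta_0$ weakly-$*$ as $\rho\to0$. If $\psi\in C_c^\infty(\R^2)$ and $\rho$ is small enough, \eqref{defect} gives
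\begin{equation}\label{scaled}
\la\om^\rho(s)-\om^\rho(0),\psi\ra=\int_0^sF\big(\rho^2s',\,\rho^2\psi(\cdot/\rho)\big)\,ds' .
\end{equation}
The Hessians of $\psi$ and of $\rho^2\psi(\cdot/\rho)$ have the same supremum norm. We will also use the functions
\[
g_r(x):=\min\{1,r/|x|\}\in C_0(\R^2),
\]
which decrease to the indicator function of $\{0\}$ as $r\to0$.

\begin{Proposition}\label{blowup}
There is a sequence $\rho\to0$ along which, for all $g\in C_0(\R^2)$,
\begin{equation}\label{nodisp}
\la\om^\rho(1),g\ra\to m\,g(0),\qquad\int_0^1\la|\om^\rho(s)|,g\ra\,ds\to|m|\,g(0).
\end{equation}
\end{Proposition}

\begin{proof}
We use only \eqref{crude}, \eqref{lebesgue} and Lemma \ref{lift} to estimate the variations of $\om$. These estimates are insensitive to the sign of $\om$, so it suffices to treat the case $m\geq0$.

By \eqref{crude}, \eqref{scaled} and Lemma \ref{ascoli}, there is a sequence $\rho\to0$ along which $\om^\rho(s)$ converges weakly-$*$, uniformly in $s$, to a weakly-$*$ continuous $\bar\om(s)$. We have $\bar\om(0)=m\delta_0$ and $\|\bar\om(s)\|\leq M$.

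\emph{Step 1: the limit is nonnegative.} Let $g\in C_c(\R^2;[0,1])$ and $r>0$. For small $\rho$ we have $g(\cdot/\rho)\leq g_r$. Hence, by \eqref{lebesgue},
\[
\limsup_{\rho\to0}\int_0^1\la\om^\rho_-(s),g\ra\,ds\leq\lim_{\rho\to0}\frac1{\rho^2}\int_0^{\rho^2}\la\om_-(t),g_r\ra\,dt=\la\om_-(0),g_r\ra .
\]
As $r\to0$, the right-hand side tends to $\om_-(0,\{0\})$, which is zero because $m\geq0$. The masses being bounded, we conclude that $\int_0^1\la\om_-^\rho(s),|g|\ra\,ds\to0$ for all $g\in C_0(\R^2)$.

It follows that $\bar\om(s)\geq0$ for almost every $s$, and then for every $s$ by continuity. Since $|\om^\rho|=\om^\rho+2\om^\rho_-$, it also follows that
\begin{equation}\label{absconv}
\int_0^1\la|\om^\rho(s)|,g\ra\,ds\to\int_0^1\la\bar\om(s),g\ra\,ds\quad\text{for all }g\in C_0(\R^2).
\end{equation}

\emph{Step 2: the limit is supported at the origin.} Let $\psi\in C_c^\infty(\R^2)$ be supported in $B_{2L}$ and rigid on $B_L$. In \eqref{scaled} we apply Lemma \ref{lift}, with both radii equal to $\rho L$. Note that $\Theta_{\rho L,\rho L}(\rho y)=\Theta_{L,L}(y)$. Letting $\rho\to0$ and using \eqref{absconv}, we get, for all $s\in[0,1]$,
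\begin{equation}\label{limitlift}
|\la\bar\om(s),\psi\ra-m\psi(0)|\leq C\|\nabla^2\psi\|_\infty\int_0^1\la\bar\om(s'),\Theta_{L,L}\ra\,ds' .
\end{equation}
We choose the lift of a rotation, $\psi(y):=|y|^2\chi(y/L)$. Its Hessian is bounded independently of $L$. Since $\bar\om(s)\geq0$ and $\psi\geq0$,
\[
\int_{B_L}|y|^2\,d\bar\om(s,y)\leq C\int_0^1\la\bar\om(s'),\Theta_{L,L}\ra\,ds' .
\]
As $L\to\infty$, the weight $\Theta_{L,L}\leq1$ tends to zero pointwise, so the right-hand side tends to zero. Therefore $\bar\om(s)$ is supported at the origin for every $s$.

\emph{Step 3: its mass is constant.} The right-hand side of \eqref{limitlift} is now known to vanish. Taking $\psi=\chi$ and $L=1$, we find that $\bar\om(s)=m\delta_0$ for all $s$. With \eqref{absconv}, this proves \eqref{nodisp}.
\end{proof}

\subsection{Vanishing of the defect}\label{secvanish}

\begin{proof}[Proof of Theorem \ref{thmdefect}]
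Let $A$ be a trace-free symmetric matrix with $|A|\leq1$. We use the stream functions of the associated strain,
\[
\phi_r(x):=\tfrac12(Ax\cdot x)\,\chi(x/r)=r^2\phi_1(x/r).
\]
Their Hessians are bounded independently of $r$.

These test functions detect the defect. Indeed, as $r\to0$, we have $\nabla^2\phi_r(x)\to A\,\mathbf 1_{\{x=0\}}$ for every $x$. Also $\nabla\phi_r(0)=0$, so for each fixed $(x,y)$ we have $H_{\phi_r}(x,y)=0$ when $r$ is small. Finally $\|R_{\phi_r}\|_\infty\leq Cr$. By dominated convergence,
\begin{equation}\label{detect}
\lim_{r\to0}F(0,\phi_r)=A:D(0,\{0\}).
\end{equation}

We now compute this limit in a second way. Fix $r\leq r_0$, and let $\rho<r$ run through the sequence of Proposition \ref{blowup}. We write $\phi_r=\phi_\rho+(\phi_r-\phi_\rho)$. By \eqref{scaled},
\begin{equation}\label{twoterms}
\frac1{\rho^2}\int_0^{\rho^2}F(t,\phi_r)\,dt=\la\om^\rho(1)-\om^\rho(0),\phi_1\ra+\frac1{\rho^2}\int_0^{\rho^2}F(t,\phi_r-\phi_\rho)\,dt .
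\end{equation}
As $\rho\to0$, the left-hand side tends to $F(0,\phi_r)$ by \eqref{lebesgue}. The first term on the right tends to zero, because both $\om^\rho(1)$ and $\om^\rho(0)$ converge to $m\delta_0$.

For the last term, note that $\phi_r-\phi_\rho$ vanishes on $B_\rho$ and is supported in $B_{2r}$. Thus Lemma \ref{lift} applies to it. Moreover
\[
\Theta_{\rho,r}=g_r-\zeta(\cdot/\rho),\qquad\text{where }\zeta(y):=\max\{1-|y|,0\}.
\]
The last term of \eqref{twoterms} is therefore bounded in absolute value by
\[
C\Big(\frac1{\rho^2}\int_0^{\rho^2}\la|\om(t)|,g_r\ra\,dt-\int_0^1\la|\om^\rho(s)|,\zeta\ra\,ds+r\Big).
\]
We let $\rho\to0$, using \eqref{lebesgue} for the first integral and \eqref{nodisp} for the second. This gives
\[
|F(0,\phi_r)|\leq C\big(\la|\om(0)|,g_r\ra-|m|+r\big).
\]
The right-hand side tends to zero with $r$, since $\la|\om(0)|,g_r\ra\to|m|$.

Comparing with \eqref{detect}, we obtain $A:D(0,\{0\})=0$ for every trace-free symmetric $A$. Hence $D(0,\{0\})=0$. The point $z$ was arbitrary, and the set of times in Lemma \ref{goodtimes} does not depend on it. So $D(t)$ has no atom for almost every $t$.

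Finally, \eqref{atomic} implies \eqref{dominated} with $\Lambda=CM$, and it also implies that $D(t)$ is purely atomic. In that case $D(t)=0$ for almost every $t$.
\end{proof}

Theorem \ref{thmconv} follows from Proposition \ref{propdefect} and Theorem \ref{thmdefect}.

\subsection{Regularized sequences}

Let $\om_0$ be as in Theorem \ref{thmexist}. Its negative part is an integrable function, so
\[
\kappa(\lambda):=\int\max\{\om_{0,-}-\lambda,0\}\,dx\to0\quad\text{as }\lambda\to\infty.
\]
Suppose that the negative parts of a sequence of approximate solutions are functions which satisfy
\begin{equation}\label{equi}
\int\max\{\om^n_-(t)-\lambda,0\}\,dx\leq\kappa(\lambda)\quad\text{for all }n,\ t\geq0,\ \lambda\geq0 .
\end{equation}
Then $\om^n_-(t)$ gives a mass at most $\pi\delta^2\lambda+\kappa(\lambda)$ to any disk of radius $\delta$. The integral in \eqref{nodipole} is thus at most $TM(\pi\delta^2\lambda+\kappa(\lambda))$ for every $\lambda$. Hence \eqref{equi} implies \eqref{nodipole}.

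\begin{proof}[Proof of Theorem \ref{thmexist}]
We restrict $\om_0$ to an increasing sequence of compact sets exhausting $\Omega$, and we convolve with nonnegative mollifiers of small enough radii. This gives $\om_0^n\in C_c^\infty(\Omega)$ with $\om_0^n\to\om_0$ weakly-$*$ and $\|\om^n_0\|\leq\|\om_0\|$. By Jensen's inequality, \eqref{equi} holds at $t=0$.

Let $\om^n$ be the corresponding global smooth solutions of \eqref{euler}--\eqref{BS}; see \cite{MPbook}. They are transported by area-preserving flows, so $\|\om^n(t)\|\leq\|\om_0\|$ and \eqref{equi} holds at all times. They satisfy \eqref{approx} with $k_n=1$ and $\nu_n=0$. Theorem \ref{thmconv} then provides a weak solution $\om$, with $\|\om(t)\|\leq\|\om_0\|$.

By \eqref{equi}, every weak-$*$ limit point of $\om^n_-(t)$ is absolutely continuous. The singular part of $\om(t)$ is therefore nonnegative. If $\om_0\geq0$, then $\om^n\geq0$, and so $\om\geq0$.
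\end{proof}

\begin{proof}[Proof of Theorem \ref{thmappli} (i) and (ii)]
Let $\nu>0$ and $\om_0\in\BM(\R^2)$. By \cite{GMO}, the equation
\[
\partial_t\om+\div(\om\,K*\om)=\nu\Delta\om
\]
has a global solution which is smooth for $t>0$, is bounded in $L^1$ by $\|\om_0\|$, and tends weakly-$*$ to $\om_0$ as $t\to0$. It is obtained as a limit of solutions with mollified data. It is unique among solutions in $C((0,\infty);L^1\cap L^\infty)$ which are bounded in $L^1$ \cite{GG}.

For smooth solutions, the integral of the convex function $\max\{-\om-\lambda,0\}$ does not increase in time. By Jensen's inequality and lower semicontinuity, the solutions with viscosities $\nu_n$ and datum $\om_0$ satisfy \eqref{equi}. They also satisfy \eqref{approx} with $k_n=1$: one integrates from a positive time, which can be sent to zero because $H_\phi$ is bounded. Part (i) now follows from Theorem \ref{thmconv}.

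The point vortex system reads $\dot x_j=\sum_{i\neq j}\gamma_iK(x_j-x_i)$. When the intensities $\gamma_j$ are positive, it has global solutions without collisions \cite{MPbook}. By symmetrization, $\sum_j\gamma_j\delta_{x_j(t)}$ is a weak solution. It is nonnegative, so part (ii) follows from Theorem \ref{thmconv}.
\end{proof}

\subsection{Point vortices in an integrable background}

\begin{proof}[Proof of Theorem \ref{thmappli} (iii)]
Here we regularize the kernel and keep the initial datum. Let $k_n(r):=r^2/(r^2+n^{-2})$ and $K_n(x):=k_n(|x|)K(x)$. This kernel is smooth, odd, divergence free, bounded and Lipschitz. By Picard's theorem, applied to $X^n-\mathrm{Id}$ in the space of bounded continuous functions, the problem
\[
\partial_tX^n(t,a)=\int K_n\big(X^n(t,a)-X^n(t,b)\big)\,d\om_0(b),\qquad X^n(0,a)=a,
\]
has a global solution. It is the flow of a smooth divergence free field. The image of $\om_0$ under $X^n(t,\cdot)$ is
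\[
\om^n(t)=\sum_{j=1}^N\gamma_j\delta_{z_j^n(t)}+f^n(t),
\]
where $z_j^n(t):=X^n(t,a_j)$ and $f^n(t)$ is a rearrangement of $f_0$. These measures satisfy \eqref{approx} with $\nu_n=0$, and they satisfy \eqref{equi}. By Theorem \ref{thmconv}, a subsequence converges to a weak solution $\om$.

It remains to control the trajectories. Let $\gamma:=\min_j\gamma_j$. There is $r_1>0$ such that, for all $n$ and $t$, the integral of $|f^n(t)|$ over any disk of radius $2r_1$ is at most $\gamma/4$. Fix $r\leq r_1$, two times $s$ and $t$, and an index $j$. Put $\phi:=\chi((\cdot-z_j^n(s))/r)$. Then $\la\om^n(s),\phi\ra\geq3\gamma/4$, while \eqref{approx} gives
\[
|\la\om^n(t)-\om^n(s),\phi\ra|\leq CM^2|t-s|/r^2 .
\]
Hence there is $c>0$, independent of $n$ and $r$, such that $\la\om^n(t),\phi\ra\geq\gamma/2$ whenever $|t-s|\leq cr^2$. The function $f^n(t)$ accounts for at most $\gamma/4$ of this quantity. So one of the points $z_i^n(t)$ lies within distance $2r$ of $z_j^n(s)$.

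In other words, for $|s-t|\leq cr^2$ the continuous curve $s\mapsto z_j^n(s)$ stays in the union of the $N$ disks of radius $2r$ centered at the points $z^n_i(t)$. It stays in a single connected component of this union, and therefore
\[
|z_j^n(s)-z_j^n(t)|\leq4Nr\quad\text{for }|s-t|\leq cr^2,\ r\leq r_1 .
\]
The curves $z_j^n$ are thus bounded in $C^{1/2}_{loc}$, and along a subsequence they converge locally uniformly to curves $z_j$. Then $f^n(t)$ converges weakly-$*$ to $f(t):=\om(t)-\sum_j\gamma_j\delta_{z_j(t)}$. Since the $f^n(t)$ are rearrangements of $f_0$, the limit is an integrable function and satisfies the stated bounds.
\end{proof}

\subsection{Mirror symmetry}

In this last case both signs may concentrate, and we must keep them apart near the axis. We use the boundary estimate of \cite{LNX01,LNX06}, which is also the one used in \cite{Sueur}. The point is that it can be proved without any bound on the energy.

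\begin{proof}[Proof of Theorem \ref{thmappli} (iv)]
Being odd, $\om_0$ vanishes on the axis. We approximate its restriction to $\{x_2>0\}$ by nonnegative functions in $C_c^\infty(\{x_2>0\})$, of mass at most $M:=\|\om_0\|$, and we extend them by odd reflection. The corresponding smooth solutions $\om^n$ remain odd, and their flows preserve each half-plane. Thus $\om^n_+$ is the restriction of $\om^n$ to $\{x_2>0\}$, and it is transported by the velocity
\[
u^n(x)=\int\big(K(x-y)-K(x-\tilde y)\big)\,\om^n_+(y)\,dy .
\]

Let $P_h(\xi):=h/(\pi(\xi^2+h^2))$ be the Poisson kernel. The first component of $-K(x-\tilde y)$ is $\frac12P_{x_2+y_2}(x_1-y_1)$. Taking $\phi(x):=\arctan x_1$ and symmetrizing the term which contains $K(x-y)$, we get
\[
\frac d{dt}\la\om^n_+,\phi\ra=\iint H_\phi\,d\om^n_+\,d\om^n_++\frac12\iint\frac{P_{x_2+y_2}(x_1-y_1)}{1+x_1^2}\,d\om^n_+(x)\,d\om^n_+(y).
\]
The functions $\phi$ and $H_\phi$ are bounded. Hence the integral over $(0,T)$ of the last term, whose integrand is nonnegative, is at most $\pi M+CTM^2$.

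Fix $L>0$, let $\mu^n(t)$ be the restriction of $\om^n_+(t)$ to $\{|x_1|\leq L\}$, and set
\[
q^n(t,\xi):=\int P_{x_2}(\xi-x_1)\,d\mu^n(t,x).
\]
The semigroup property of the Poisson kernel gives
\begin{equation}\label{trace}
\int_0^T\|q^n(t)\|_{L^2(\R)}^2\,dt=\int_0^T\!\iint P_{x_2+y_2}(x_1-y_1)\,d\mu^n(x)\,d\mu^n(y)\,dt\leq C_{L,T,M}.
\end{equation}

For $a\in\R$, let $E_{a,\delta}:=\{|x_1-a|\leq\delta,\ 0<x_2\leq\delta\}$. If $x\in E_{a,\delta}$, then
\[
\int_{a-2\delta}^{a+2\delta}P_{x_2}(\xi-x_1)\,d\xi\geq\frac12 .
\]
By the Cauchy--Schwarz inequality, it follows that
\[
\mu^n(t,E_{a,\delta})\leq2\int_{a-2\delta}^{a+2\delta}q^n(t,\xi)\,d\xi\leq4\sqrt\delta\,\|q^n(t)\|_{L^2(\R)} .
\]
Now if $x_2>0>y_2$ and $|x-y|\leq\delta$, then $x\in E_{y_1,\delta}$. Therefore, when $\mathcal K\subset\{|x_1|\leq L\}$, the integral in \eqref{nodipole} is at most
\[
4M\sqrt\delta\int_0^T\|q^n(t)\|_{L^2(\R)}\,dt .
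\]
By \eqref{trace} this is $O(\sqrt\delta)$, uniformly in $n$. Theorem \ref{thmconv} applies. The oddness and the sign in $\{x_2>0\}$ are preserved under weak-$*$ limits, which completes the proof.
\end{proof}

\section*{Appendix}

\subsection*{Proof of Lemma \ref{ascoli}}

Choose a countable subset of $C_c^\infty(\mathcal O)$ which is dense in $C_0(\mathcal O)$. By the Arzel\`a--Ascoli theorem and a diagonal extraction, there is a subsequence along which $\la\mu^n(\cdot),\phi\ra$ converges uniformly to a continuous function, for each $\phi$ in this set. The uniform bound on the masses extends this property to all of $C_0(\mathcal O)$. The limit defines a weakly-$*$ continuous family $\mu$.

The tensor products converge when tested against functions of the form $g(x)h(y)$. These functions span a dense subspace of $C_0(\mathcal O\times\mathcal O)$, and the masses are bounded, so the last assertion follows.

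\subsection*{Proof of Lemma \ref{goodtimes}}

We first check measurability in time. For $g\in C_0(\R^2)$, the function $\la\om(t),g\ra$ is a pointwise limit of continuous functions of $t$, as one sees by cutting off $g$ near $\partial\Omega$. For $g\geq0$,
\[
\la|\om(t)|,g\ra=\sup\big\{\la\om(t),h\ra:\ h\in C_c(\Omega),\ |h|\leq g\big\}
\]
is lower semicontinuous in $t$. Hence $\la\om_\pm(t),g\ra$ is measurable. The function $\Q_\phi[\om(t)]$ is the pointwise limit, as $\delta\to0$, of the continuous functions obtained by replacing $H_\phi$ with $(1-\beta_\delta)H_\phi$. Hence $F(t,\phi)$ is measurable too.

Let $(\mathcal K_i)_i$ be compact sets whose interiors exhaust $\Omega$. For each $i$, choose a countable set which is dense, for the $C^2$ norm, among the smooth functions supported in $\mathcal K_i$. Choose also a countable dense subset of $C_0(\R^2)$. By Lebesgue's differentiation theorem, for almost every $t_0$, \eqref{lebesgue} holds for all $\phi$ and $g$ in these countable sets. For every $t$ we have
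\[
|F(t,\phi)|\leq C_i\|\phi\|_{C^2}\quad\text{if }\supp\phi\subset\mathcal K_i,\qquad|\la\om_\pm(t),g\ra|\leq M\|g\|_\infty .
\]
These bounds extend \eqref{lebesgue} to all $\phi$ and $g$, at the same times $t_0$.

\end{document}
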